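\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newcommand{\proof}{\noindent {\sc Proof. }}
\newcommand{\fin}{$\Box$\par\medskip}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\se}{\subseteq}

\title{Uniformization and the Three Forms of the\\ Normal Moore Space Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Uniformization of ladder systems lies behind both the Whitehead problem and the normal Moore space problem. Eklof, Mekler and Shelah \cite{EMS} used it to decide implications between different forms of the Whitehead problem, and the implication they left open was proved by Po\'or and Shelah \cite{PS}. The last section of \cite{EMS} treats normal spaces built from ladder systems, for which only monochromatic colorings need to be uniformized. Such spaces do not exhaust the topological problem. If $V=L$, all normal first countable spaces are collectionwise Hausdorff \cite{F74}, and yet there is a normal nonmetrizable Moore space \cite{F82}.

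The general problem has three classical forms.
\begin{itemize}
\item[(F)] Every normal first countable space is collectionwise normal.
\item[(M)] Every normal Moore space is metrizable.
\item[(A)] Every metacompact normal Moore space is metrizable.
\end{itemize}
Statement (M) is the normal Moore space conjecture, and (A) is Alexandroff's conjecture on normal spaces with a uniform base. By Bing's theorem \cite{B}, (F) $\Rightarrow$ (M) $\Rightarrow$ (A). Fleissner \cite{F82} showed that all three fail under CH, and also if there is no inner model with a measurable cardinal. All three follow from the Product Measure Extension Axiom, PMEA (Nyikos \cite{N}), and all three hold after supercompactly many Cohen reals are added (Dow, Tall and Weiss \cite{DTW}). This leaves two questions.
\begin{itemize}
\item If there is a normal nonmetrizable Moore space, is there a metacompact one?
\item If some normal first countable space is not collectionwise normal, is there a normal nonmetrizable Moore space?
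\end{itemize}
The first appears in Tall's problem list \cite{T90}; see \cite{W,P} for the surrounding problems. The closest earlier results known to us are affirmative answers in special cases. Heath \cite{H} answered the first question for separable spaces, and Tall \cite{T74} answered both for spaces which are not collectionwise Hausdorff. We answer the first question affirmatively in ZFC, and the second negatively, relative to large cardinals.

\begin{theorem}\label{one}
The following are equivalent:

\noindent (a) There is a normal nonmetrizable Moore space.

\noindent (b) There is a metacompact normal nonmetrizable Moore space.

\noindent (c) There is a branch system which satisfies uniformization and is not separated.
\end{theorem}

Branch systems, defined in Section 1, generalize tree-like ladder systems. So the full normal Moore space problem is equivalent to a uniformization problem. The new part of the theorem is the implication from (a) to (c).

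\begin{theorem}\label{two}
Suppose that $\kappa$ is supercompact and that there is an inaccessible cardinal above $\kappa$. Then there is a generic extension in which every normal Moore space is metrizable, but some normal first countable space is not collectionwise normal.
\end{theorem}

Thus (A) $\Leftrightarrow$ (M), while (M) does not imply (F). Some large cardinal hypothesis is necessary here, by \cite{F82}. It follows that the normal Moore space conjecture implies neither PMEA nor the set-theoretic proposition of \cite{T72}, since each of these implies (F).

In our model, a forcing of size $\kappa^+$ adds measures like those used by Nyikos. Consequently, separating an arbitrary discrete family reduces to refining an open cover of size $\kappa^+$, and in a Moore space this can be done. The counterexample is a space in which it cannot. Section 2 constructs that space from a new uniformization principle, Section 3 forces the principle by a directed closed forcing, and Section 4 assembles the model.

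\section*{Preliminaries}

All spaces are $T_1$. A {\em Moore space} is a regular space with a {\em development}, that is, a sequence of open covers ${\cal G}_k$ such that for each point $y$ the sets ${\rm St}(y,{\cal G}_k)=\bigcup\{G\in{\cal G}_k: y\in G\}$ form a base at $y$. A space is {\em metacompact} (respectively, {\em screenable}) if every open cover has a point-finite (respectively, $\sigma$-disjoint) open refinement.

Let $\{Y_\alpha:\alpha<\Lambda\}$ be a discrete family of closed sets. It is {\em separated} if there are pairwise disjoint open sets $O_\alpha\supseteq Y_\alpha$. It is {\em $\sigma$-separated} if there are open sets $O_{n,\alpha}$ ($n<\omega$), pairwise disjoint for each fixed $n$, with $Y_\alpha\se\bigcup_n O_{n,\alpha}$. A space is {\em collectionwise normal} if all such families are separated; metrizable spaces have this property.

We use two theorems of Bing \cite{B}. Every open cover of a Moore space has a $\sigma$-discrete closed refinement, and every normal screenable Moore space is metrizable.

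\begin{lemma}\label{sigma}
A normal Moore space in which every discrete family of closed sets is $\sigma$-separated is metrizable.
\end{lemma}

\proof Given an open cover, take a $\sigma$-discrete closed refinement. For each of its countably many discrete families $\{Y_\alpha\}$, take sets $O_{n,\alpha}$ as above and intersect them with a member of the cover containing $Y_\alpha$. The result is a $\sigma$-disjoint open refinement. \fin

\begin{lemma}\label{isol}
Let $B$ be a closed subset of $X$ whose complement consists of isolated points. If any two disjoint closed subsets of $B$ have disjoint neighborhoods in $X$, then $X$ is normal.
\end{lemma}

\proof Let $C_0,C_1$ be disjoint closed sets, and let $V_i\supseteq C_i\cap B$ be disjoint open sets. Then the sets $(V_i\cup C_i)\setminus C_{1-i}$ are open and disjoint. \fin

A {\em ladder} on an ordinal $\delta$ is a strictly increasing $\omega$-sequence cofinal in $\delta$. We write $s=^*t$ if the functions $s$ and $t$ have the same domain and differ at only finitely many places. In forcing, $q\le p$ means that $q$ is stronger than $p$.

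\section{The First Question}

Let $B$ be a set of $\omega$-sequences, and let $T_m=\{x\rest m: x\in B\}$. The members of the sets $T_m$ are called {\em nodes}. A {\em branch system} is a pair $(B,E)$, where each member of $E$ is an unordered pair of distinct nodes of the same length. For a node $s$, let $E(s)$ be the set of pairs in $E$ having a member which extends $s$ (possibly $s$ itself).

The system {\em satisfies uniformization} if for every $m$ and every $c\colon T_m\to 2$ there are $f\colon E\to 2$ and $f^*\colon B\to\omega$ such that
$$f(e)=c(x\rest m)\quad\mbox{for all } x\in B \mbox{ and } e\in E(x\rest f^*(x)).$$
It is {\em separated} if there is $h\colon B\to\omega$ such that $E(x\rest h(x))\cap E(y\rest h(y))=\emptyset$ whenever $x(0)\ne y(0)$. The values of $f^*$ and $h$ may always be increased.

For example, a tree-like ladder system $\eta$ gives a branch system. Take one constant sequence for each $\delta$, and pair the nodes of length $k+1$ belonging to $\delta$ and $\gamma$ when $\eta_\delta(k)=\eta_\gamma(k)$. Uniformization then amounts to uniformization of the monochromatic colorings of $\eta$.

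The space in the next proposition is of the kind used by Navy and by Fleissner \cite{F82}.

\begin{proposition}\label{cb}
If some branch system satisfies uniformization and is not separated, then there is a metacompact normal nonmetrizable Moore space.
\end{proposition}

\proof Let $X$ be the disjoint union of $B$ and $E$. The points of $E$ are isolated. The basic neighborhoods of $x\in B$ are the sets $U(x\rest k)$, where
$$U(s)=\{y\in B: s\se y\}\cup E(s).$$
A member of $E$ lies in only finitely many of the sets $U(s)$. Hence $X$ is $T_1$, and the covers $\{U(s): s\in T_k\}\cup\{\{e\}: e\in E\}$ form a development. Given an open cover, consider the minimal nodes $s$ for which $U(s)$ is contained in a member of the cover. No point lies in more than two of the corresponding sets $U(s)$. Together with the singletons from $E$ they form a point-finite open refinement.

Let $c\colon T_m\to2$, and take $f,f^*$ as in the definition, with $f^*\ge m$. The two open sets
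$$\bigcup\{U(x\rest f^*(x)): c(x\rest m)=i\}\qquad(i<2)$$
are disjoint. Now let $C,D$ be disjoint closed subsets of $B$. For each $m$ apply this observation to the coloring with $c(s)=0$ if and only if no member of $D$ extends $s$. We get open sets $V_m$ which cover $C$ and whose closures miss $D$. In the same way we get open sets $V'_m$ which cover $D$ and whose closures miss $C$. Then
$$\bigcup_m\Big(V_m\setminus\bigcup_{j\le m}\overline{V'_j}\Big)
\quad\mbox{and}\quad
\bigcup_m\Big(V'_m\setminus\bigcup_{j\le m}\overline{V_j}\Big)$$
are disjoint neighborhoods of $C$ and $D$. By Lemma~\ref{isol}, $X$ is normal.

The sets $\{x\in B: x(0)=a\}$ form a discrete family of closed sets. A separation of this family would show that the system is separated. So $X$ is not metrizable. \fin

For the converse we pair two nodes only when they come from the same discrete family of the given space. This discards many pairs. It does no harm because there are only countably many such families, and by Lemma~\ref{sigma} we need only contradict $\sigma$-separation.

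\begin{proposition}\label{ac}
If there is a normal nonmetrizable Moore space, then some branch system satisfies uniformization and is not separated.
\end{proposition}

\proof Let $X$ be the space and $\langle{\cal G}_k\rangle$ a development. By Lemma~\ref{sigma} there is a discrete family $\{Y_\alpha:\alpha<\Lambda\}$ of closed sets which is not $\sigma$-separated. For each $k$ let $\bigcup_n{\cal F}_{k,n}$ be a closed refinement of ${\cal G}_k$ with each ${\cal F}_{k,n}$ discrete. For each member $F$ of this refinement choose $G_k(F)\in{\cal G}_k$ containing $F$.

For $y\in Y_\alpha$ choose a sequence
$$x_y=\langle\alpha,\langle n_0,F_0\rangle,\langle n_1,F_1\rangle,\dots\rangle
\quad\mbox{with}\quad y\in F_k\in{\cal F}_{k,n_k}.$$
Since $\bigcap_kF_k=\{y\}$, this sequence determines $y$. Let $B$ be the set of all the $x_y$. For a node $s=\langle\alpha,\langle n_0,F_0\rangle,\dots,\langle n_{r-1},F_{r-1}\rangle\rangle$, call $\langle n_0,\dots,n_{r-1}\rangle$ the {\em type} of $s$, and put
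$$C(s)=Y_\alpha\cap\bigcap_{k<r}F_k,\qquad W(s)=\bigcap_{k<r}G_k(F_k),$$
where an empty intersection is $X$. The sets $W(x_y\rest k)$, $k\ge1$, form a decreasing base at $y$. Let $E$ consist of the pairs $\{s,t\}$ of nonempty nodes of the same type such that $s(0)\neq t(0)$ and $W(s)\cap W(t)\ne\emptyset$.

To verify uniformization, let $c\colon T_m\to2$; we can assume $m\ge1$. For a fixed type $\sigma$, the sets $C(s)$ with $s\in T_m$ of type $\sigma$ form a discrete family of closed sets. By normality there are disjoint open sets $V^\sigma_0,V^\sigma_1$ with $C(s)\se V^\sigma_{c(s)}$ for all these $s$. For $x=x_y$ we have $y\in C(x\rest m)$, so we can choose $f^*(x)\ge m$ such that
$$W(x\rest f^*(x))\se V^\sigma_{c(x\rest m)},$$
where $\sigma$ is the type of $x\rest m$.

Suppose that $e$ belongs to both $E(x\rest f^*(x))$ and $E(x'\rest f^*(x'))$. If one member of $e$ extends both nodes, then $x\rest m=x'\rest m$. Otherwise $x\rest m$ and $x'\rest m$ have the same type, and $W(x\rest f^*(x))$ meets $W(x'\rest f^*(x'))$. In either case $c(x\rest m)=c(x'\rest m)$. Hence the required $f$ exists.

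Finally, suppose that $h\ge1$ witnesses that the system is separated. For each type $\sigma$ let
$$O_{\sigma,\alpha}=\bigcup\{W(x\rest h(x)): x\in B,\ x(0)=\alpha,\ x\rest h(x)\mbox{ has type }\sigma\}.$$
For fixed $\sigma$ these sets are pairwise disjoint, since a common point would give a pair $\{x\rest h(x),x'\rest h(x')\}\in E$ with $x(0)\ne x'(0)$. Also $Y_\alpha\se\bigcup_\sigma O_{\sigma,\alpha}$. There are only countably many types, so the family is $\sigma$-separated, a contradiction. \fin

Since (b) trivially implies (a), Propositions \ref{cb} and \ref{ac} prove Theorem~\ref{one}.

\section{The Second Question}

Let $\nu$ be a regular uncountable cardinal. A sequence $\bar t=\langle t_\xi:\xi<\nu\rangle$ of functions $t_\xi\colon\xi\to2$ is {\em coherent} if $t_\xi=^*t_{\xi'}\rest\xi$ whenever $\xi<\xi'$. We call it {\em ambiguous} if for every unbounded $A\se\nu$ and all sufficiently large $\eta<\nu$ there are $\xi,\xi'\in A$ above $\eta$ with $t_\xi(\eta)=0$ and $t_{\xi'}(\eta)=1$.

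Fix a coherent $\bar t$. A {\em mask} is a triple $\langle K,L,m\rangle$, with $K,L\se\nu$ and $m<\omega$, such that
$$K\cap t_\xi^{-1}(0)\quad\mbox{and}\quad L\cap t_\xi^{-1}(1)\quad\mbox{are finite for every }\xi<\nu.$$
A mask remains a mask if we increase $m$ or add finitely many points to $K$. By coherence, it also remains a mask if, for some $\xi$, we add $t_\xi^{-1}(1)$ to $K$ and $t_\xi^{-1}(0)$ to $L$. An {\em assignment} on a set of ordinals gives a mask $\langle K_\alpha,L_\alpha,m_\alpha\rangle$ to each $\alpha$ in the set.

An {\em edge system} on $\lambda$ is a set $E$ of quadruples $\langle\delta,\alpha,n,\eta\rangle$ with $\alpha<\delta<\lambda$, $n<\omega$ and $\eta<\nu$. We call $\delta$ the {\em upper end} of the edge, $\alpha$ its {\em lower end}, $n$ its {\em height} and $\eta$ its {\em position}. An assignment {\em cuts} this edge if
$$n<m_\delta\quad\mbox{or}\quad\eta\in L_\delta\quad\mbox{or}\quad\eta\in K_\alpha.$$
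We say that $E$ {\em satisfies $\bar t$-uniformization} if for every $Z\colon\lambda\to\nu$ some assignment on $\lambda$ cuts all edges of $E$ whose two ends have different values under $Z$. We say that $E$ is {\em nontrivial} if for every $g\colon\lambda\to\nu$ there is $\delta$ such that for every $n$ there is an edge $\langle\delta,\alpha,n,\eta\rangle\in E$ with $\eta\ge g(\alpha)$ and $\eta\ge g(\delta)$.

\begin{theorem}\label{space}
Suppose that $\bar t$ is coherent and ambiguous, and that some nontrivial edge system satisfies $\bar t$-uniformization. Then there is a normal first countable space which is not collectionwise normal.
\end{theorem}

\proof Let $E$ be such a system on $\lambda$. Put $Y=\{\xi<\nu:{\rm cf}(\xi)=\omega\}$ and $Y_\alpha=\{\alpha\}\times Y$. The space $X$ is the disjoint union of $\lambda\times Y$ and $E$, and the points of $E$ are isolated. For $\xi\in Y$, $\zeta<\xi$ and $m<\omega$, the basic neighborhood $U(\alpha,\xi,\zeta,m)$ of $\langle\alpha,\xi\rangle$ consists of
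\begin{itemize}
\item the points $\langle\alpha,\xi'\rangle$ with $\xi'\in Y\cap(\zeta,\xi]$;
\item the edges with lower end $\alpha$ and position $\eta\in(\zeta,\xi)$ such that $t_\xi(\eta)=0$;
\item the edges with upper end $\alpha$, height at least $m$, and position $\eta\in(\zeta,\xi)$ such that $t_\xi(\eta)=1$.
\end{itemize}
If $\xi'\in Y\cap(\zeta,\xi)$, then $t_{\xi'}$ and $t_\xi$ agree on a final segment of $\xi'$. So this set contains a basic neighborhood of each of its points, and we have defined a topology. It is $T_1$, and it is first countable because the members of $Y$ have cofinality $\omega$. The sets $Y_\alpha$ form a discrete family of closed copies of the subspace $Y$ of $\nu$. The map $\rho\colon X\to\nu+1$ which sends $\langle\alpha,\xi\rangle$ to $\xi$, and each edge to its position, is continuous.

We show first that $X$ is normal. Let $C,D$ be disjoint closed subsets of $\lambda\times Y$, with sections $C_\alpha,D_\alpha\se Y$. The closures of $C_\alpha$ and $D_\alpha$ in $\nu+1$ are disjoint. Indeed, they have no common point in $Y$, and below a common limit point of uncountable cofinality there would be one of cofinality $\omega$. Since $\nu+1$ is compact and zero-dimensional, there is a clopen set $W_\alpha\se\nu+1$ which contains $C_\alpha$ and misses $D_\alpha$.

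Clopen subsets of $\nu+1$ are finite unions of intervals, so there are only $\nu$ of them. Thus some assignment cuts every edge $\langle\delta,\alpha,n,\eta\rangle$ with $W_\delta\ne W_\alpha$. Let $N_\alpha$ consist of $Y_\alpha$, the edges with lower end $\alpha$ and position outside $K_\alpha$, and the edges with upper end $\alpha$, height at least $m_\alpha$ and position outside $L_\alpha$. By the definition of a mask, $N_\alpha$ is open. An edge which is cut lies in at most one of these sets. Therefore $N_\alpha\cap N_\beta\neq\emptyset$ implies $W_\alpha=W_\beta$, and so
$$\bigcup_\alpha\big(N_\alpha\cap\rho^{-1}[W_\alpha]\big)\quad\mbox{and}\quad
\bigcup_\alpha\big(N_\alpha\setminus\rho^{-1}[W_\alpha]\big)$$
are disjoint neighborhoods of $C$ and $D$. By Lemma~\ref{isol}, $X$ is normal.

Now let $O_\alpha\supseteq Y_\alpha$ be open sets. For each $\alpha$, the pressing down lemma gives $\zeta_\alpha<\nu$, $k_\alpha<\omega$ and an unbounded set of $\xi\in Y$ such that $U(\alpha,\xi,\zeta_\alpha,k_\alpha)\se O_\alpha$. By ambiguity there is $g(\alpha)<\nu$ with the following property: among the edges with position at least $g(\alpha)$, the set $O_\alpha$ contains all those with lower end $\alpha$, and all those with upper end $\alpha$ and height at least $k_\alpha$. Take $\delta$ as in the definition of nontriviality for this $g$, and a corresponding edge $\langle\delta,\alpha,k_\delta,\eta\rangle$. This edge lies in $O_\delta\cap O_\alpha$. So the family $\{Y_\alpha\}$ is not separated. \fin

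\section{Uniformization by a closed forcing}

The usual way to force uniformization at a large cardinal adds a non-reflecting stationary set of ordinals of cofinality $\omega$, which is incompatible with a supercompact cardinal below. The principle of Section 2 can be forced without doing so.

\begin{theorem}\label{force}
Let $\bar t$ be a coherent sequence on a regular uncountable cardinal $\nu$, and let $\lambda>\nu$ be inaccessible, with $2^\lambda=\lambda^+$. There is a forcing ${\mathbb P}$, in which every directed set of size less than $\nu$ has a lower bound, that adds a nontrivial edge system on $\lambda$ satisfying $\bar t$-uniformization.
\end{theorem}

The proof occupies this section. A {\em block} on $\delta$ is a partial function from $\delta$ to $\nu$ whose restriction to each $\gamma<\delta$ has range bounded in $\nu$. A {\em frame} on $\beta$ is a sequence $\Gamma=\langle B_\delta,\ell_\delta:\delta<\beta\rangle$, where $B_\delta$ is a block on $\delta$, and $\ell_\delta$ is either empty or a ladder on $\delta$. The {\em edges of $\Gamma$} are the quadruples $\langle\delta,\alpha,n,\eta\rangle$ such that
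$$\ell_\delta\ne\emptyset,\qquad \ell_\delta(n)\le\alpha<\ell_\delta(n+1),\qquad B_{\ell_\delta(n+1)}(\alpha)=\eta.$$
A frame is {\em cuttable} if some assignment cuts all its edges.

\begin{lemma}\label{cut}
Let $\Gamma$ be a frame on $\beta+1$, where $\beta$ is a limit ordinal. Let $\langle\beta_i:i<\theta\rangle$ be strictly increasing and cofinal in $\beta$, and suppose that each $\Gamma\rest(\beta_i+1)$ is cuttable. Let $D$ be the set of limit points $\delta\le\beta$ of this sequence with $\ell_\delta\neq\emptyset$. If $|D|<\nu$, then $\Gamma$ is cuttable.
\end{lemma}

\proof The intervals $I_i=(\beta_i+1)\setminus\bigcup_{i'<i}(\beta_{i'}+1)$ partition $\beta$. On $I_i$ use an assignment which cuts all edges of $\Gamma\rest(\beta_i+1)$, and at $\beta$ use any mask. If $\delta\in I_i\setminus D$ has a ladder, then $\delta>\min I_i$; increase $m_\delta$ so that $\ell_\delta(m_\delta)\in I_i$. Now every edge with upper end outside $D$ is cut.

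Let $S=\{\ell_\delta(n):\delta\in D,\ n<\omega\}$. Since $|S|<\nu$, there is $\xi<\nu$ greater than all values of $B_{\varepsilon'}\rest\varepsilon$, for all $\varepsilon<\varepsilon'$ in $S$. For a given $\alpha$, at most one $\varepsilon\in S$ satisfies $B_\varepsilon(\alpha)\ge\xi$, since it must be the least member of $S$ above $\alpha$. Add this value $B_\varepsilon(\alpha)$, if it exists, to $K_\alpha$. Also add $t_\xi^{-1}(1)$ to every $K_\alpha$ and $t_\xi^{-1}(0)$ to every $L_\alpha$. The first change cuts the edges with upper end in $D$ and position at least $\xi$. The second cuts all edges with position less than $\xi$. \fin

We define forcings ${\mathbb P}_i$ for $i\le\lambda^+$ by recursion, together with ${\mathbb P}_j$-names $\dot Z_j$ ($j<\lambda^+$) for functions from $\lambda$ to $\nu$. The choice of the names is specified below. A condition $p\in{\mathbb P}_i$ consists of
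\begin{itemize}
\item an ordinal $\beta^p<\lambda$, its {\em top}, and a cuttable frame $\Gamma^p$ on $\beta^p+1$;
\item a set $s^p\se i$ of size less than $\lambda$, its {\em support};
\item for each $j\in s^p$, an assignment $u^p_j$ on $\beta^p+1$.
\end{itemize}
Write $p\rest j$ for the result of deleting the assignments with index at least $j$. We require that for each $j\in s^p$, $p\rest j$ belongs to ${\mathbb P}_j$ and forces that $u_j^p$ cuts every edge of $\Gamma^p$ whose ends have different values under $\dot Z_j$. We put $q\le p$ if $\Gamma^q\supseteq\Gamma^p$, $s^q\supseteq s^p$, and $u^q_j\supseteq u^p_j$ for all $j\in s^p$. Let ${\mathbb P}={\mathbb P}_{\lambda^+}$.

Let $\Gamma$ be a cuttable frame on $\beta'+1$, and let $\beta\le\beta'$. A {\em filler} on $(\beta,\beta']$ is an assignment on that interval such that each edge with upper end $\delta>\beta$ either has height less than $m_\delta$, or has both ends in the interval and is cut. We obtain one by restricting an assignment which cuts all edges and then increasing the numbers $m_\delta$. Enlarging the masks of a filler gives a filler.

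\begin{lemma}\label{amalg}
Let $j\le i$, $p\in{\mathbb P}_i$ and $q\in{\mathbb P}_j$, with $q\le p\rest j$. Let $w$ be a filler for $\Gamma^q$ on $(\beta^p,\beta^q]$. Then adjoining to $q$ the assignments $u^p_k\cup w$, for $k\in s^p\setminus j$, gives a condition $r\le p,q$.
\end{lemma}

\proof By induction on $k$, $r\rest k$ is a condition extending $p\rest k$. For $k\in s^p\setminus j$ it therefore forces the requirement on $u^r_k$ for the edges of $\Gamma^p$. The remaining edges are cut by $w$. \fin

It follows that ${\mathbb P}_j$ is a complete suborder of ${\mathbb P}_i$, and that if $p$ forces $\dot Z_j(\alpha)=\gamma$, then so does $p\rest j$. The top of a condition can be increased at will, by appending empty blocks and ladders and using a filler. Any index can be added to the support, by using an assignment which cuts all edges.

Consider a decreasing sequence of conditions, of limit length less than $\lambda$, whose tops increase strictly to $\beta$. Its {\em limit} is obtained by taking unions in each coordinate, and then putting the empty block, the empty ladder and the masks $\langle\emptyset,\emptyset,0\rangle$ at $\beta$. The sequence is {\em continuous} if each term with limit index is the limit of its predecessors.

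\begin{lemma}\label{closed}
(a) The limit of a continuous sequence is a condition. It remains one if the empty block at its top is replaced by any block.

\noindent (b) Every directed subset of ${\mathbb P}$ of size less than $\nu$ has a lower bound.

\noindent (c) ${\mathbb P}$ satisfies the $\lambda^+$-chain condition.
\end{lemma}

\proof (a) The frame of the limit $q$ is cuttable by Lemma~\ref{cut}, with $D=\emptyset$. Each of its edges belongs to some term of the sequence, since there is no ladder at the top. By induction on $j$, $q\rest j$ is a condition extending $p\rest j$ for every term $p$. So it forces the requirement on $u^q_j$.

(b) Take unions in each coordinate. If the tops have no maximum, complete the result at their supremum as in the definition of the limit. The frame is then cuttable by Lemma~\ref{cut}, because there are fewer than $\nu$ limit points. By directedness each assignment is defined up to the top. Now argue as in (a).

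(c) There are fewer than $\lambda$ masks, and $\lambda^{<\lambda}=\lambda$. By the $\Delta$-system lemma, among any $\lambda^+$ conditions there are two which have the same frame and agree on the intersection of their supports. Their union is a condition. \fin

Every ${\mathbb P}$-name for a function from $\lambda$ to $\nu$ is therefore equivalent to a ${\mathbb P}_j$-name for some $j<\lambda^+$. Each such ${\mathbb P}_j$ has size $\lambda$, and $2^\lambda=\lambda^+$. So by the usual bookkeeping we can arrange that every function from $\lambda$ to $\nu$ in the extension is named by some $\dot Z_j$.

Let $E$ be the set of edges of the frames in the generic filter. The generic union of the assignments $u_j^p$ cuts every edge of $E$ whose ends have different values under $Z_j$. Thus $E$ satisfies $\bar t$-uniformization.

It remains to prove nontriviality. We want to put a ladder on a new ordinal $\delta$, but the values $Z_j(\delta)$ will be decided only afterwards. We therefore prepare a condition for each possibility. This follows Shelah's method for forcing uniformization (see \cite{S,ES}).

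\begin{lemma}\label{nontriv}
Let $p^*$ force that $\dot g\colon\lambda\to\nu$. There are $r\le p^*$, $\delta$ and $\eta$ such that $r$ forces $\dot g(\delta)=\eta$, and for every $n$ there is an edge $\langle\delta,\alpha_n,n,\eta\rangle$ of $\Gamma^r$ such that $r$ forces $\dot g(\alpha_n)=\eta$.
\end{lemma}

\proof Let $J\se\lambda^+$ have size less than $\lambda$. A {\em $J$-family} is a family $\langle p_\pi:\pi\in{}^J\nu\rangle$ of conditions with a common frame, whose supports contain $J$, such that for all $i\le\lambda^+$,
\begin{equation}\label{coh}
\pi\rest i=\pi'\rest i\quad\mbox{implies}\quad p_\pi\rest i=p_{\pi'}\rest i.
\end{equation}
The construction has $\omega$ rounds. Round $n$ strengthens a $J_n$-family with top $\varepsilon_n$ to a $J_n$-family $\langle p^n_\pi\rangle$ with top $\varepsilon_{n+1}$.

For round $0$, let $J_0=s^{p^*}$ and start with $p_\pi=p^*$ for all $\pi$. After round $n$, let $J_{n+1}$ be the union of the supports of the $p^n_\pi$. It has size less than $\lambda$ because $\lambda$ is inaccessible. For $\pi\in{}^{J_{n+1}}\nu$, start round $n+1$ with $p^n_{\pi\rest J_n}$, adding the missing indices of $J_{n+1}$ by means of one fixed assignment which cuts all edges. This gives a $J_{n+1}$-family.

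\medskip\noindent{\em Round $n$.}
Well-order the pairs $\langle\eta,\sigma\rangle\in\nu\times{}^{J_n}\nu$ lexicographically, with $\eta$ compared first, and treat them in turn. The order type is a limit ordinal less than $\lambda$. At limit steps take the limit for each $\pi$; this preserves (\ref{coh}).

Suppose that $\langle p_\pi\rangle$ is the current family, with top $\beta$, and that we are to treat $\langle\eta,\sigma\rangle$. Ask whether there are $q\le p_\sigma$ and $\alpha\in(\beta,\beta^q]$ such that
\begin{equation}\label{ask}
q\mbox{ forces that }\dot g(\alpha)=\eta\mbox{ and }\dot Z_j(\alpha)=\sigma(j)\mbox{ for all }j\in J_n.
\end{equation}
If so, choose such $q$ and $\alpha$, and call $\alpha$ the {\em candidate} for $\langle\eta,\sigma\rangle$. If not, let $q$ be any extension of $p_\sigma$ with a larger top. Choose a filler $w$ for $\Gamma^q$ on $(\beta,\beta^q]$. If there is a candidate $\alpha$, arrange that $\eta\in K_\alpha$ in $w$.

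Replace $p_\sigma$ by $q$. For $\pi\ne\sigma$, let $d(\pi)$ be the least index at which $\pi$ and $\sigma$ differ. By (\ref{coh}), $q\rest d(\pi)\le p_\pi\rest d(\pi)$. Replace $p_\pi$ by the condition which Lemma~\ref{amalg} produces from $p_\pi$, $q\rest d(\pi)$ and $w$.

To check (\ref{coh}) for the new family, suppose $\pi\rest i=\pi'\rest i$. If these agree with $\sigma\rest i$, both new conditions restrict to $q\rest i$. Otherwise $d(\pi)=d(\pi')<i$, and below $i$ the two new conditions are obtained in the same way from the same data.

At the end of the round, take limits once more, and let $\varepsilon_{n+1}$ be the top. As the block on $\varepsilon_{n+1}$, use the function which sends the candidate for $\langle\eta,\sigma\rangle$ to $\eta$. The candidates are distinct, and those below a given $\gamma<\varepsilon_{n+1}$ belong to a bounded set of values $\eta$, so this is a block. We have now defined $\langle p^n_\pi\rangle$. It has the following property.
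\begin{itemize}
\item[$(*)$] Let $\alpha$ be the candidate for $\langle\eta,\sigma\rangle$ in round $n$, let $\pi\in{}^{J_n}\nu$, and let $j\in J_n$. Then either $p^n_\pi\rest j$ forces $\dot Z_j(\alpha)=\pi(j)$, or $\eta\in K_\alpha$ in the $j$th assignment of $p^n_\pi$.
\end{itemize}
Indeed, if $\pi$ and $\sigma$ agree up to and including $j$, then $p_\pi^n\rest j\le q\rest j$, and (\ref{ask}) gives the first alternative. Otherwise $d(\pi)\le j$, and the $j$th assignment was extended by $w$.

\medskip\noindent{\em Choosing a member of the family.}
Let $\delta=\sup_n\varepsilon_n$ and $J=\bigcup_nJ_n$. Let $\Gamma^*$ be the union of the frames constructed, with the empty block and the ladder $\ell_\delta(n)=\varepsilon_n$ at $\delta$. It is cuttable by Lemma~\ref{cut}. Its edges with upper end $\delta$ and height $n$ are the quadruples $\langle\delta,\alpha,n,\eta\rangle$ where $\alpha$ is the candidate in round $n$ for some $\langle\eta,\sigma\rangle$.

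We go through $J$ in increasing order, defining $\pi\colon J\to\nu$ and a continuous sequence of conditions. The first condition has frame $\Gamma^*$ and empty support. Write $p^n$ for $p^n_{\pi\rest J_n}$. By (\ref{coh}), $p^n\rest i$ is determined as soon as $\pi\rest i$ is. We arrange that when $j\in J$ is reached, the current condition lies in ${\mathbb P}_j$ and extends $p^n\rest j$ for every $n$. The supports of all the $p^n$ lie in $J$, so this is preserved at limit steps.

At $j$, extend the current condition within ${\mathbb P}_j$ to a condition $r'$, with a larger top, which decides $\dot Z_j(\delta)$. Let $\pi(j)$ be the value. Let $n_0$ be least with $j\in J_{n_0}$. Define an assignment $u$ on $\beta^{r'}+1$ as follows. Below $\delta$ it is the union of the $j$th assignments of the $p^n$, $n\ge n_0$, which are now determined. At $\delta$ it is $\langle\emptyset,\emptyset,n_0\rangle$. Above $\delta$ it is a filler.

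We claim that $r'$ forces the requirement on $u$ as a $j$th assignment. For edges with upper end below $\delta$, this holds because $r'\le p^n\rest j$ for all $n$. Edges with upper end above $\delta$ are cut by the filler. An edge $\langle\delta,\alpha,n,\eta\rangle$ is cut if $n<n_0$. If $n\ge n_0$, then by $(*)$ it is cut or $r'$ forces $\dot Z_j(\alpha)=\pi(j)=\dot Z_j(\delta)$. So adjoining $u$ to $r'$ gives a condition, which we take as the next term.

When $J$ is exhausted we have a condition which extends every $p^n$ and forces $\dot Z_j(\delta)=\pi(j)$ for all $j\in J$. Extend it to a condition $r$ which forces $\dot g(\delta)=\eta$ for some $\eta$.

Fix $n$, and consider the step of round $n$ at which $\langle\eta,\pi\rest J_n\rangle$ was treated. The condition $r$ and the ordinal $\delta$ show that the answer to the question asked there was yes. So a candidate $\alpha_n$ was chosen, and $p^n$ forces $\dot g(\alpha_n)=\eta$. The edges $\langle\delta,\alpha_n,n,\eta\rangle$ are as required. \fin

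By density, $E$ is nontrivial. This proves Theorem~\ref{force}.

\section{Measure-theoretic Considerations}

We now prove Theorem~\ref{two}. The idea of passing to an intermediate model, over which a further forcing restores a large cardinal, is due to Kunen \cite{K}.

Let $\kappa$ be supercompact, let $\lambda>\kappa$ be inaccessible, and put $\nu=\kappa^+$. By Laver's theorem \cite{L}, after a forcing of size $\kappa$ the supercompactness of $\kappa$ is preserved by every $\kappa$-directed closed forcing. We then add a Cohen subset of $\kappa^+$ and a Cohen subset of $\lambda^+$. So we may assume that in the ground model $V$ the cardinal $\kappa$ is indestructible in this sense, $2^\kappa=\nu$, and $2^\lambda=\lambda^+$.

Let $b\colon\nu\to2$ be generic over $V$ for ${}^{<\nu}2$, ordered by extension, and let
$$R=\{t\in{}^{<\nu}2: t=^*b\rest{\rm dom}(t)\}.$$
Order the $=^*$-classes of members of ${}^{<\nu}2$ by extension modulo finite. The map which takes a function to its class is a projection of forcings, because an extension of $t$ modulo finite can be changed at finitely many places to an actual extension. Hence $V_1=V[R]$ is a generic extension of $V$, and $b$ is generic over $V_1$ for the quotient forcing, which is $R$ ordered by extension. Note that $|R|=\nu$. In $V_1$ choose $t_\xi\in R$ with domain $\xi$ for each $\xi<\nu$. The sequence $\bar t$ is coherent.

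Let ${\mathbb P}$ be the forcing of Theorem~\ref{force}, as defined in $V_1$, and let $G$ be ${\mathbb P}$-generic over $V[b]$. Put $V_2=V_1[G]$. The model $V[b]$ has no new $\kappa$-sequences of ordinals. So it has the same subsets of ${\mathbb P}$ of size at most $\kappa$ as $V_1$, and the closure property of ${\mathbb P}$ holds in $V[b]$. It follows that
\begin{itemize}
\item $\kappa$ is supercompact in $V_2[b]=V[b][G]$;
\item $V$, $V_2$ and $V_2[b]$ have the same $\kappa$-sequences of ordinals, and in particular $\kappa$ is measurable in $V_2$.
\end{itemize}
Let ${\mathbb B}$ be the measure algebra of ${}^\kappa2$, with its usual measure $\bf m$. It is the same in these three models. Let $H\colon\kappa\to2$ be ${\mathbb B}$-generic over $V_2[b]$. Our model is
$$N=V_2[H].$$
By the product lemma, $b$ is $R$-generic over $N$, and $N[b]=V_2[b][H]$.

\begin{proposition}\label{notF}
In $N$ there is a normal first countable space which is not collectionwise normal.
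\end{proposition}

\proof We verify the hypotheses of Theorem~\ref{space} in $N$. Suppose that $\bar t$ is not ambiguous. Then there are $i<2$ and unbounded sets $A,D\se\nu$ in $N$ such that $t_\xi(\eta)\ne i$ whenever $\eta\in D$, $\xi\in A$ and $\eta<\xi$. Every member of $R$ has extensions in $R$ of all greater lengths, and $R$ is closed under finite changes. So by genericity $b(\eta)=i$ for unboundedly many $\eta\in D$. For $\xi\in A$ above infinitely many of these, this contradicts $t_\xi=^*b\rest\xi$.

Let $E\in V_2$ be the edge system added by $G$. Since ${\mathbb B}$ is c.c.c., each function from $\lambda$ to $\nu$ in $N$ is pointwise bounded by one in $V_2$. So $E$ remains nontrivial.

Finally, let $\dot Z\in V_2$ be a ${\mathbb B}$-name for a function $Z\colon\lambda\to\nu$. In $V_2$, color $\alpha$ by the sequence of Boolean values $\langle\,\|\dot Z(\alpha)=\gamma\|:\gamma<\nu\rangle$. Only countably many terms are nonzero, so there are at most $\nu^{\aleph_0}=\nu$ colors. Ordinals with the same color have the same value under $Z$. So an assignment which works for this coloring also works for $Z$. \fin

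The next lemma is the Solovay--Kunen construction of a measure in a random extension (see \cite{So,F84}). We need its explicit form.

\begin{lemma}\label{measure}
Let $U$ be a $\kappa$-complete ultrafilter on a set $A$, where $\kappa>2^{\aleph_0}$. Let $f_\alpha\colon A\to\kappa$ ($\alpha<\Lambda$) be pairwise distinct and nonconstant modulo $U$. Then in the extension by a ${\mathbb B}$-generic $H$ there is a countably additive probability measure $\mu$ on all subsets of $A$ such that
\begin{equation}\label{half}
\mu\{a: H(f_\alpha(a))\ne H(f_\beta(a))\}=1/2\quad\mbox{whenever }\alpha\neq\beta.
\end{equation}
\end{lemma}

\proof Let $\dot D$ name a subset of $A$. For $c\in{\mathbb B}$ the number ${\bf m}(c\wedge\|a\in\dot D\|)$ has a constant value ${\bf m}_{\dot D}(c)$ for $U$-almost all $a$. Since $U$ is countably complete, ${\bf m}_{\dot D}$ is a countably additive measure on ${\mathbb B}$, and ${\bf m}_{\dot D}\le{\bf m}$. Its Radon--Nikodym derivative is a measurable function into $[0,1]$, and hence names a real. Let $\mu(D)$ be this real.

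If $c$ forces $\dot D=\dot D'$, the two derivatives agree on $c$, so $\mu$ is well defined. If $\dot D$ is forced to be the disjoint union of the $\dot D_n$, then ${\bf m}_{\dot D}=\sum_n{\bf m}_{\dot D_n}$. So $\mu$ is countably additive, and clearly $\mu(A)=1$.

Let $\dot D$ name the set in (\ref{half}). Any $c\in{\mathbb B}$ depends on countably many coordinates. For $U$-almost all $a$, the ordinals $f_\alpha(a)$ and $f_\beta(a)$ are distinct and are not among these coordinates. Hence ${\bf m}_{\dot D}(c)={\bf m}(c)/2$, which gives (\ref{half}). \fin

We apply the lemma in two ways.
\begin{itemize}
\item[(I)] In $V_2$, take $\Lambda=\nu$, $A=\kappa$ and $U$ nonprincipal. Let the functions $f_\alpha$ be above the identity and strictly increasing with $\alpha$ modulo bounded sets. Then $\mu\in N$.
\item[(II)] In $V_2[b]$, take any cardinal $\Lambda>\nu$, a fine $\kappa$-complete ultrafilter $U$ on $A=[\Lambda]^{<\kappa}$, and $f_\alpha(a)={\rm otp}(a\cap(\kappa+\alpha))$. Then $\mu\in N[b]$. However, $A$ and the sequence $\langle f_\alpha\rangle$ belong to $V_2$, because $b$ adds no $\kappa$-sequences of ordinals.
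\end{itemize}

\begin{proposition}\label{M}
In $N$ every normal Moore space is metrizable.
\end{proposition}

\proof Work in $N$. Let $X$ be a normal Moore space and $\{Y_\alpha:\alpha<\Lambda\}$ a discrete family of closed sets. By adding empty sets, we can assume that $\Lambda$ is as in (I) or (II); take the corresponding $A$, $f_\alpha$ and $\mu$.

We begin with Nyikos's argument \cite{N}. In both cases the colorings $Z_a(\alpha)=H(f_\alpha(a))$, for $a\in A$, form a family in $N$. So we can choose in $N$ disjoint open sets $V_a^0,V_a^1$ such that $Y_\alpha\se V_a^{Z_a(\alpha)}$ for all $\alpha$. Call an open set $O\in N$ {\em $\alpha$-small} if
$$\mu\{a: O\se V_a^{Z_a(\alpha)}\}>3/4.$$
By first countability and countable additivity, each point of $Y_\alpha$ has an $\alpha$-small neighborhood. Suppose that $O$ is $\alpha$-small and $O'$ is $\beta$-small, where $\alpha\ne\beta$. By (\ref{half}) there is $a$ with $Z_a(\alpha)\ne Z_a(\beta)$, $O\se V_a^{Z_a(\alpha)}$ and $O'\se V_a^{Z_a(\beta)}$. So $O\cap O'=\emptyset$.

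In case (I) smallness is defined in $N$, and the unions of the $\alpha$-small sets separate the family. Thus every discrete family of at most $\nu$ closed subsets of $X$ is separated.

In case (II) smallness is defined in $N[b]$. Take an $R$-name for $\mu$, and an initial segment $t^*$ of $b$ which forces that it names a probability measure on all subsets of $A$ satisfying (\ref{half}). For $t\in R$ extending $t^*$, define in $N$
$$O_{t,\alpha}=\bigcup\{O: t\mbox{ forces that $O$ is $\alpha$-small}\}.$$
For fixed $t$ these open sets are pairwise disjoint. Each point of $Y_\alpha$ lies in $O_{t,\alpha}$ for some initial segment $t$ of $b$. So the sets $\bigcup_\alpha(O_{t,\alpha}\cap Y_\alpha)$, indexed by $t$, form a relatively open cover of the closed subspace $\bigcup_\alpha Y_\alpha$.

This subspace is a Moore space. Taking a $\sigma$-discrete closed refinement and grouping its members, we cover it by closed sets
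$$F_{n,t}\se\bigcup_\alpha(O_{t,\alpha}\cap Y_\alpha)$$
such that for each $n$ the family $\{F_{n,t}\}_t$ is discrete. This family has at most $\nu$ members, so by case (I) there are open sets $G_{n,t}\supseteq F_{n,t}$, pairwise disjoint for fixed $n$. Put
$$O'_{n,\alpha}=\bigcup_t\,(G_{n,t}\cap O_{t,\alpha}).$$
For fixed $n$ these sets are pairwise disjoint, and $Y_\alpha\se\bigcup_nO'_{n,\alpha}$. Thus every discrete family of closed subsets of $X$ is $\sigma$-separated, and $X$ is metrizable by Lemma~\ref{sigma}. \fin

Propositions \ref{notF} and \ref{M} prove Theorem~\ref{two}.

In $N[b]$ the family $\{Y_\alpha\}$ of Theorem~\ref{space} becomes separated: attach an edge of position $\eta$ to its lower end if $b(\eta)=0$, and to its upper end if $b(\eta)=1$. Every proper initial segment of $b$ belongs to $N$ and separates the corresponding initial segments of the sets $Y_\alpha$. The proof of Proposition~\ref{M} cannot combine these separations, because the cover of $Y_\alpha$ by its proper initial segments has no $\sigma$-discrete closed refinement.

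\end{document}
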